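# The unipotent Torelli theorem for metric graphs and the nilpotent monodromy of degenerating curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the unipotent Torelli conjecture and the hyperellipticity conjecture of Cheng and Katz, together with an unpointed version. We deduce that the topological type of a semistable degeneration of curves is determined by its monodromy on the three-step nilpotent quotient of the fundamental group. We also prove that the tropical Ceresa class vanishes only for hyperelliptic tropical curves, answering a question of Corey, Ellenberg and Li.

## 1. Introduction

### 1.1. The harmonic volume

A metric graph $\Gamma$ is a finite connected graph with edge lengths $\ell_e>0$, regarded as a metric space. Put $\Lambda=H_1(\Gamma,\mathbb Z)$, $V=H_1(\Gamma,\mathbb R)$ and $J=V/\Lambda$. The cycle pairing $\langle c,d\rangle=\sum_e\ell_ec_ed_e$ makes $V$ Euclidean and identifies $H^1(\Gamma,\mathbb Z)$ with the dual lattice $\Lambda^*\subset V$.

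For an oriented edge $e$, define $b_e\in\Lambda^*$ by $\langle b_e,c\rangle=c_e$. Let $\xi$ be the $V$-valued 1-form equal to $b_e\,ds$ on $e$. For a path $\gamma$, set
$$[\gamma]=\int_\gamma\xi\in V,\qquad I(\gamma)=\int_{s_1<s_2}\gamma^*\xi(s_1)\otimes\gamma^*\xi(s_2)\in V\otimes V .$$
If $\gamma$ is a loop, $[\gamma]$ is its homology class. Chen's formulas read
$$I(\gamma\gamma')=I(\gamma)+I(\gamma')+[\gamma]\otimes[\gamma'],\qquad I(\gamma)+I(\gamma)^{\mathsf t}=[\gamma]\otimes[\gamma].\tag{1}$$
On loops based at $v$, the map $I$ therefore induces a homomorphism
$$\mu_v:\Lambda\to(V\otimes V)/(\Lambda\otimes\Lambda).$$
This is the *harmonic volume* of Cheng and Katz [CK].

Write $t\wedge c=t\otimes c-c\otimes t$. If $\beta$ is a path from $v$ to $p$, then (1) gives
$$\mu_v=\mu_p+[\beta]\wedge(\cdot).\tag{2}$$
So the class $\bar\mu$ of $\mu_v$ modulo the maps $t\wedge(\cdot)$, $t\in V$, is independent of $v$.

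The *integration algebra* of $(\Gamma,v)$ is the ring $\mathbb Z\pi_1(\Gamma,v)/\mathfrak a^3$, where $\mathfrak a$ is the augmentation ideal, together with the linear extensions of $[\cdot]$ and $I$.

The Euclidean lattice $\Lambda$ does not determine $\Gamma$, since it cannot detect Whitney's 2-isomorphisms [CV, SW]. Cheng and Katz conjectured that the integration algebra determines every bridgeless pointed metric graph. They proved that it determines the base point up to finite ambiguity once the graph is known. In the 3-connected case, they showed that it determines the graph and leaves at most two choices of base point. Other refinements of the Torelli theorem use additional divisorial data [G, AP].

**Theorem A.** *Let $\Gamma,\Gamma'$ be bridgeless metric graphs and let $\phi:\Lambda\to\Lambda'$ be an isometry.*

1. *$\phi$ is induced by an isometry $\Gamma\to\Gamma'$ if and only if it carries $\bar\mu$ to $\bar\mu'$.*
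2. *$\phi$ is induced by an isometry $(\Gamma,v)\to(\Gamma',v')$ if and only if it carries $\mu_v$ to $\mu'_{v'}$. This isometry is unique.*
3. *Every isomorphism between the integration algebras of $(\Gamma,v)$ and $(\Gamma',v')$ is induced by a unique pointed isometry.*

This proves the unipotent Torelli conjecture. The hyperellipticity conjecture of [CK] follows (Corollary 3.4).

### 1.2. Monodromy

Let $\Sigma$ be a closed oriented surface of genus $g\ge2$. Let $\pi=\pi_1(\Sigma)$, with lower central series $\pi=\pi^{(1)}\supset\pi^{(2)}\supset\cdots$, and let $\Pi_k=\pi/\pi^{(k+1)}$.

A *positive multitwist* is a product $T=\prod_eT_e^{\ell_e}$ of Dehn twists about disjoint, essential, pairwise non-isotopic curves, with integers $\ell_e>0$. These are the monodromies of semistable degenerations. The *dual graph* $\Gamma$ of $T$ has an edge of length $\ell_e$ for each curve. It has a vertex for each complementary component, weighted by the genus of that component. Vertices of genus zero have valence at least three. We write $\bar\Gamma$ for the metric graph obtained by contracting all bridges.

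Oda [O] proved that the monodromy on the three-step quotient detects good reduction. Asada, Matsumoto and Oda [AMO] extracted numerical invariants of the dual graph from nilpotent monodromy. The graph itself has been reconstructed from much larger objects: the whole pro-$l$ fundamental group [Mo], or the unipotent fundamental groupoid on all points of the curve [BD]. With integer coefficients, one nilpotent quotient suffices.

**Theorem B.** *For positive multitwists $T,T'$ on $\Sigma$, the following are equivalent.*

1. *They are conjugate in the mapping class group.*
2. *Their images in $\operatorname{Out}(\Pi_3)$ are conjugate.*
3. *Their dual graphs are isomorphic, preserving lengths and genera.*

*If their images in $\operatorname{Out}(\Pi_2)$ are conjugate, then the metric graphs $\bar\Gamma$ and $\bar\Gamma'$ are isometric.*

By [MM], condition 1 means that the corresponding minimal degenerations are topologically equivalent. Both depths are optimal. Separating twists are trivial in $\operatorname{Out}(\Pi_2)$, and the action on $\Pi_1$ depends up to conjugacy only on $g$ and the lattice $\Lambda$.

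### 1.3. The tropical Ceresa class

A *hyperelliptic involution* of a metric graph is an isometry $\iota$ with $\iota^2=1$ whose quotient is a tree. For a weighted graph, $\iota$ must also fix the vertices of positive genus.

There are two tropical Ceresa classes, both recalled in §6. Corey, Ellenberg and Li [CEL] define a class $\nu(T)$ for a multitwist. They show that it vanishes when the dual graph is hyperelliptic and that it never vanishes when the dual graph is $K_4$. They ask whether it can vanish for a non-hyperelliptic graph. Amini, Corey and Monin [ACM] define pointed and unpointed classes for arbitrary real edge lengths, and Shnidman and Sweeting [SS2, §1] ask when the pointed class is nonzero. The previous general criteria [CL, R] concern coarser invariants and treat the edge lengths as indeterminates.

**Theorem C.**

1. *For a bridgeless metric graph, the pointed Ceresa class of [ACM] corresponds to $2\mu_v$ under an explicit isomorphism. It vanishes if and only if some hyperelliptic involution fixes $v$. The unpointed class vanishes if and only if the graph is hyperelliptic.*
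2. *For a positive multitwist in genus $g\geq3$, we have $\nu(T)=0$ if and only if its weighted dual graph is hyperelliptic.*

Clemens asked whether a curve with trivial Ceresa cycle must be hyperelliptic (see [SS1, §1.3]). We obtain this conclusion for its dual graph.

**Corollary D.** *Let $X$ be a smooth projective curve of genus at least three over $K=\mathbb C((t))$. Suppose its Ceresa cycle at some point of $X(\bar K)$ is rationally equivalent to zero over $\bar K$. Then the weighted metric dual graph of its stable reduction is hyperelliptic.*

The main idea is that the difference of two equal harmonic volumes yields an integral self-adjoint operator. The maximum principle confines its spectrum to an interval of length less than two, which forces the operator to be scalar. This allows us to delete an edge and argue by induction. Integrality and positivity are both essential to the argument, and we do not claim an $l$-adic version of Theorem B.

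## 2. Preliminaries

A *circuit* is an embedded circle. A *block* is a metric graph that contains a circuit and has no cut point. The blocks of $\Gamma$ are its maximal subgraphs of this kind, and $\Lambda$ is the orthogonal sum of their cycle lattices. We use Whitney's ear decomposition: a block other than a circle is obtained from a smaller block by attaching an arc at two distinct points.

All functions on graphs are continuous and piecewise polynomial. We identify a 1-form $\eta$ with its coefficients $\eta_e(s)$ on oriented edges, and put
$$\operatorname{div}\eta=\sum_e\eta_e'\,ds+\sum_v\Big(\sum_{e\text{ leaving }v}\eta_e(0)\Big)\delta_v,\qquad \Delta f=\operatorname{div}df .$$
The following facts are standard.

- The divergence-free, or *harmonic*, real forms are the forms $\xi_c=\langle\xi,c\rangle$ with $c\in V$.
- Every form is uniquely the orthogonal sum of a harmonic form and an exact form.
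- The equation $\Delta f=-m$ is solvable if and only if $m$ has total mass zero, and then $f$ is unique up to a constant. The *energy* $\mathcal E(m)=\int f\,dm=\int(f')^2ds$ is positive unless $m=0$.

For a function $f$, define the self-adjoint operator $M_f$ on $V$ by
$$\langle M_fc,d\rangle=\sum_ec_ed_e\int_ef\,ds .$$
This pairing appears in [CK, §7]. The harmonic part of $f\xi_c$ is $\xi_{M_fc}$, and the spectrum of $M_f$ lies in $[\min f,\max f]$.

The first lemma belongs to the known theory of flow lattices [BHN, CV, SW]. We include a proof.

**Lemma 2.1.**

(a) *In any orthogonal decomposition of $\Lambda$, the cycle lattice of each block lies in one summand.*

(b) *The set $\{\pm b_e: e\text{ not a bridge}\}$ depends only on the Euclidean lattice $\Lambda$.*

*Proof.* (a) Let $\Lambda=\Lambda_1\perp\Lambda_2$, and let $c$ be the $\Lambda_1$-component of a circuit $C$. Then
$$0=\langle c,C-c\rangle=\sum_e\ell_ec_e(C_e-c_e).$$
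Each term is nonpositive, so each term vanishes. Thus $c$ is supported on $C$ and equals $0$ or $C$. Every circuit therefore lies in one summand.

Now suppose $H_1(G,\mathbb Z)\subset\Lambda_1$ for a subgraph $G$ that is a block, and attach an arc to $G$. There are two circuits through the arc whose difference is a nonzero element of $H_1(G,\mathbb Z)$. Both must lie in $\Lambda_1$. Induction along an ear decomposition proves (a).

(b) Put $\|c\|_1=\sum_e\ell_e|\langle b_e,c\rangle|$. For $c\in\Lambda$ we have $\langle c,c\rangle\ge\|c\|_1$, with equality for circuits. An integral flow is a sum of circuits directed along it. Hence
$$\|c\|_1=\min\Big\{\sum_i\langle c_i,c_i\rangle:\ c=\sum_ic_i,\ c_i\in\Lambda\Big\}.$$
The lattice thus determines $\|\cdot\|_1$ on $\Lambda$, and so on $V$ by homogeneity and continuity. This norm fails to be differentiable exactly on the hyperplanes $b_e^\perp$, for $e$ not a bridge. Each such $b_e$ is primitive in $\Lambda^*$, so its hyperplane determines it up to sign. ∎

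The next lemma is of Kronecker type.

**Lemma 2.2.** *Let $D$ be a self-adjoint endomorphism of an orthogonally indecomposable Euclidean lattice. If its spectrum lies in an interval of length less than $2$, then $D$ is multiplication by an integer.*

*Proof.* After subtracting an integer, the spectrum lies in $[-\frac32,\frac32]$. Let $P(x)=x(x^2-1)(x^2-2)$. Then $|P|\le4/\sqrt{27}$ for $|x|\le1$, and $|P|\le15/32$ for $1\le|x|\le\frac32$. So the powers of the integral operator $P(D)$ tend to zero. It is therefore nilpotent, and being self-adjoint it is zero.

The eigenvalues $\pm\sqrt2$ could only occur together, which the length bound excludes. So the spectrum lies in $\{0,1\}$ or in $\{0,-1\}$. Then $D$ or $-D$ is an integral orthogonal projection, and by indecomposability this projection is $0$ or $1$. ∎

**Lemma 2.3.** *Let $h$ be piecewise linear with integer slopes on a bridgeless graph $G$. Then $h$ is constant in each of the following cases.*

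(a) *$\Delta h=\delta_p-\delta_q$.*

(b) *$G$ is a block other than a circle, $\Delta h=\delta_{p_1}+\delta_{p_2}-\delta_{q_1}-\delta_{q_2}$, and $M_h$ is scalar.*

*Proof.* Suppose $h$ is not constant, and take a generic $y\in(\min h,\max h)$. Since there are no bridges, $h^{-1}(y)$ has at least two points. The sum of the absolute slopes at these points equals the mass of $\Delta h$ on $\{h<y\}$. This mass is therefore at least two, which proves (a).

In case (b), each generic level has exactly two points, and $\Delta h$ is supported where $h$ is minimal or maximal. Subtract a constant so that $M_h=0$. Then $\int_Ch\,ds=0$ for every circuit $C$. In particular $\min h<0<\max h$.

For generic $y\in(0,\max h)$, the set $\{h\ge y\}$ contains no circuit. Its only leaves are the two points at level $y$, so it is an arc. Letting $y\to0$ shows that $P_+=\{h>0\}$ is an open arc of points of valence two. The same holds for $P_-=\{h<0\}$.

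Let $p,q$ be the endpoints of $P_+$. They are distinct, and no path in $\{h=0\}$ joins them, since otherwise some circuit would have positive integral. As $\Delta h$ vanishes at $p$ and $q$, each has a descending direction. So they are also the endpoints of $P_-$.

Thus $P_+\cup P_-\cup\{p,q\}$ is a circuit. Any component of its complement lies in $\{h=0\}$ and is attached at only one of $p,q$. Since $G$ has no cut point, $G$ is a circle, a contradiction. ∎

An *Abel–Jacobi map* is a map $x:\Gamma\to J$ with $dx=\xi$. It is unique up to translation.

If $\Gamma$ is bridgeless, $x$ is injective. Indeed, if $x(p)=x(q)$, then some integral chain from $p$ to $q$ is orthogonal to all cycles. This chain equals $dh$ with $\Delta h=\delta_p-\delta_q$, and Lemma 2.3(a) gives $p=q$.

## 3. The Torelli theorem

In this section we identify $\Lambda$ with $\Lambda'$ through the given isometry.

**Proposition 3.1.** *If $\Gamma,\Gamma'$ are blocks and $\bar\mu=\bar\mu'$, then some isometry $\Gamma\to\Gamma'$ induces the identity on $\Lambda$.*

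*Proof.* We use induction on the rank of $\Lambda$. In rank one, both graphs are circles of the same length. Assume the rank is at least two.

*Step 1: a common arc.* Write $\Gamma=G\cup e$, where $G$ is a block and $e$ is an arc from $w\in G$ to $u\in G$, with $u\ne w$. Put
$$b=b_e,\qquad \kappa=\langle b,b\rangle>0,\qquad V_0=b^\perp,\qquad \Lambda_0=\Lambda\cap V_0=H_1(G,\mathbb Z).$$
By Lemma 2.1(b), $b=b_{e'}$ for some oriented edge $e'$ of $\Gamma'$. Deleting $e'$ leaves a graph whose cycle lattice is $\Lambda_0$. This lattice is indecomposable by Lemma 2.1(a), so that graph has exactly one block $G'$.

The contraction $\Gamma'/G'$ is bridgeless with first Betti number one, so it is a circle. After enlarging $e'$, we therefore have $\Gamma'=G'\cup e'$, where $e'$ is an arc from $w'\in G'$ to $u'\in G'$.

Since $b\perp V_0$, we can write $\xi_b|_G=d\theta$ with $\theta(u)=0$. On $G$ we have $\Delta\theta=\kappa(\delta_u-\delta_w)$. By the maximum principle, $\theta$ is minimal at $u$ and maximal at $w$. Integrating $\xi_b$ around a circuit through $e$ gives $\kappa\ell_e+\theta(w)=1$. Hence
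$$0\le\theta\le1-\kappa\ell_e<1.\tag{3}$$
Define $\theta'$ on $G'$ in the same way. The operators $M_\theta$ and $M_{\theta'}$, formed on $G$ and $G'$, both act on $V_0$.

*Step 2: $M_\theta-M_{\theta'}$ is scalar.* Choose $t\in V$ with $\mu_u-\mu'_{u'}=t\wedge(\cdot)$. Represent $c\in\Lambda_0$ by a loop $\gamma$ in $G$ based at $u$, and by a loop $\gamma'$ in $G'$ based at $u'$. Then
$$E=I(\gamma)-I(\gamma')-t\wedge c$$
lies in $\Lambda\otimes\Lambda$, and it is antisymmetric by (1).

Contracting the first factor of $I(\gamma)$ with $b$ gives $\int_\gamma\theta\,\xi$. This vector lies in $V_0$, because $\int_\gamma\theta\,d\theta=0$. Pairing it with elements of $V_0$ shows that it equals $M_\theta c$. So the contraction of $E$ with $b$ is $Dc$, where
$$D=M_\theta-M_{\theta'}-\langle b,t\rangle .$$
As $b\in\Lambda^*$, it follows that $D\Lambda_0\subset\Lambda_0$.

By (3), the spectrum of $D$ lies in an interval of length less than two. Lemma 2.2 shows that $D$ is an integer. Since $b$ is primitive, we may change $t$ by an element of $\Lambda$ so that $D=0$.

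*Step 3: deleting the arc.* Now $E$ is antisymmetric and its contraction with $b$ vanishes. Hence
$$E\in(\Lambda\otimes\Lambda)\cap(V_0\otimes V_0)=\Lambda_0\otimes\Lambda_0 .$$
The orthogonal projection $P:V\to V_0$ carries $\xi|_G$ to the corresponding form of the graph $G$, and likewise for $G'$. Applying $P\otimes P$ to $E$ gives
$$I_G(\gamma)-I_{G'}(\gamma')-Pt\wedge c=E\in\Lambda_0\otimes\Lambda_0 .$$
Thus $G$ and $G'$ have the same unpointed harmonic volume. By induction we may identify them by an isometry that induces the identity on $\Lambda_0$. If $G$ is a circle, we rotate this identification so that $u=u'$.

*Step 4: reattaching the arc.* Choose $C\in\Lambda$ with $\langle b,C\rangle=1$. Write $C=e+\sigma$ in $\Gamma$ and $C=e'+\sigma'$ in $\Gamma'$, where $\sigma,\sigma'$ are integral chains on $G$. For $d\in V_0$ we have $\langle\sigma,d\rangle=\langle C,d\rangle=\langle\sigma',d\rangle$. Hence $\sigma-\sigma'=dh$, where $h$ has integer slopes and
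$$\Delta h=\delta_u-\delta_w-\delta_{u'}+\delta_{w'} .$$
So $\kappa h$ differs from $\theta-\theta'$ by a constant, and $M_h$ is scalar by Step 2.

By Lemma 2.3, $h$ is constant; we use part (a) if $G$ is a circle and part (b) otherwise. Thus $\sigma=\sigma'$, and taking boundaries gives $u=u'$ and $w=w'$. Finally,
$$\ell_e=\langle C,C\rangle-\langle\sigma,\sigma\rangle=\ell_{e'} .$$
The identification extends to an isometry $\Gamma\to\Gamma'$. It fixes $\Lambda_0$ and $C$, and hence all of $\Lambda$. ∎

For an Abel–Jacobi map $x$, put $\mu_x=\mu_p+x(p)\wedge(\cdot)$. By (2), this is independent of $p$.

**Theorem 3.2.** *Let $\Gamma,\Gamma'$ be bridgeless, with Abel–Jacobi maps $x,x'$ such that $\mu_x=\mu_{x'}$. Then there is a unique isometry $f:\Gamma\to\Gamma'$ with $x'f=x$. It induces the identity on $\Lambda$.*

*Proof.* Uniqueness follows from the injectivity of $x'$. The last assertion holds because $x$ and $x'$ both induce the identity map to $H_1(J,\mathbb Z)=\Lambda$.

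Suppose first that the graphs are blocks. In rank one, take $f=x'^{-1}x$. In higher rank, Proposition 3.1 gives $f$ with $x'f=x+t$ for some $t\in V$. The hypothesis then gives $t\wedge c\in\Lambda\otimes\Lambda$ for all $c\in\Lambda$. Letting $c$ run through a basis shows that $t\in\Lambda$.

In general, Lemma 2.1(a) matches the blocks $B_i$ of $\Gamma$ with blocks $B_i'$ of $\Gamma'$ having the same cycle lattices $\Lambda_i$. Write $J=\prod_iJ_i$. On $B_i$, the $J_i$-component of $x$ is an Abel–Jacobi map $x_i$ of $B_i$. For $j\ne i$, the $J_j$-component is a constant $t_{ij}$. For $c\in\Lambda_i$,
$$\mu_x(c)=\mu_{x_i}(c)+\sum_{j\ne i}t_{ij}\wedge c .$$
These terms lie in different factors of $\prod_{j,k}(V_j\otimes V_k)/(\Lambda_j\otimes\Lambda_k)$. So $\mu_{x_i}=\mu_{x_i'}$, and taking $c$ primitive gives $t_{ij}=t'_{ij}$.

The case of blocks now gives isometries $f_i:B_i\to B'_i$ with $x'f_i=x|_{B_i}$. Since $x$ and $x'$ are injective, the $f_i$ glue to an isometry. ∎

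*Proof of Theorem A.* The conditions in parts 1 and 2 are clearly necessary. For part 1, translate $x$ so that $\mu_x=\mu_{x'}$ and apply Theorem 3.2. For part 2, normalize $x(v)=x'(v')=0$. An isometry $f$ then satisfies $x'f=x$ if and only if it is pointed and induces $\phi$.

For part 3, an isomorphism of integration algebras preserves the nilradical $\mathfrak a/\mathfrak a^3$. It induces an isometry $\phi$ on $\mathfrak a/\mathfrak a^2=\Lambda$. By (1), $I$ maps $\mathfrak a^2/\mathfrak a^3$ isomorphically onto $\Lambda\otimes\Lambda$. Hence $\phi$ carries $\mu_v$ to $\mu'_{v'}$. It also follows that an element of $\mathfrak a/\mathfrak a^3$ is determined by its images under $[\cdot]$ and $I$, so the isomorphism is determined by $\phi$. Now apply part 2. ∎

**Lemma 3.3.** *An isometry $\iota$ of a bridgeless graph is a hyperelliptic involution if and only if it acts by $-1$ on $\Lambda$.*

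*Proof.* If $\iota$ acts by $-1$, then $x\iota=t-x$ for some $t\in J$. So $\iota^2=1$, by the injectivity of $x$. For any involution, $H_1(\Gamma/\iota,\mathbb R)\cong V^\iota$, and this vanishes exactly when $\iota$ acts by $-1$. ∎

Following [CK], call an automorphism of the integration algebra *cyclic* if it acts trivially on $\Lambda/2\Lambda$.

**Corollary 3.4.** *The integration algebra of a 2-connected pointed graph $(\Gamma,v)$ has a nontrivial cyclic automorphism if and only if some hyperelliptic involution fixes $v$.*

*Proof.* A cyclic automorphism acts on $\Lambda$ by $\pm1$ [CK, §4]. Apply Theorem A and Lemma 3.3. ∎

## 4. A normal form for multitwists

Let $T$ be a positive multitwist with dual graph $\Gamma$. Since $\xi$ vanishes on bridges, $\Gamma$ and $\bar\Gamma$ have the same cycle lattice and the same harmonic volume.

Cut $\Sigma$ into compact surfaces $\Sigma_v$ and annuli $[0,\ell_e]\times\mathbb R/\mathbb Z$. We may assume that $T$ is the identity on each $\Sigma_v$ and is $(s,\vartheta)\mapsto(s,\vartheta+s)$ on each annulus. By positivity, all the forms $ds\wedge d\vartheta$ define the same orientation of $\Sigma$. Reversing $e$ replaces $(s,\vartheta)$ by $(\ell_e-s,-\vartheta)$. Let $q:\Sigma\to\Gamma$ be the collapsing map. Fix a vertex $o$, and base $\pi$ in $\Sigma_o$.

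Choose a presentation of $\pi_1(\Sigma_v)$ with the single relation
$$\prod_i(\alpha_i,\beta_i)\prod_jp_j\partial_jp_j^{-1}=1 .$$
Here $(\cdot,\cdot)$ is the group commutator, the $\partial_j$ are the oriented boundary circles, and the $p_j$ are paths to them. Let $W_v$ be the real first homology of $\Sigma_v$ with its boundary capped off. The classes $x_i,y_i$ of $\alpha_i,\beta_i$ form a basis of $W_v$. Put $\omega_v=\sum_ix_i\wedge y_i$.

Let $W=\bigoplus_vW_v$, with integral lattice $W_{\mathbb Z}$, and set
$$H=V^+\oplus W\oplus V^-,$$
where $V^\pm=\{c^\pm:c\in V\}$ are copies of $V$. Let $SL_2$ act trivially on $W$ and in the standard way on $V^+\oplus V^-=V\otimes\mathbb R^2$. The three summands have *weights* $1,0,-1$. The lowering operator $N_0$ sends $c^+$ to $c^-$ and kills $W\oplus V^-$.

Consider the following $\wedge^2H$-valued measure on $\Gamma$, and its total mass:
$$\Omega=\sum_eb_e^+\wedge b_e^-\,ds|_e+\sum_v\omega_v\delta_v,\qquad\omega=\Omega(\Gamma).$$
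Its values are $SL_2$-invariant. Note that $\sum_e\ell_eb_e\otimes b_e=\sum_jc_j\otimes c_j$ for any orthonormal basis $(c_j)$ of $V$.

Let $L=\bigoplus_kL_k$ be the free Lie algebra on $H$ modulo $\omega$, and let $\mathfrak n=L/L_{\ge4}$. Since $\omega=0$ in $L_2$, there is a unique function $Z:\Gamma\to L_2$ with
$$\Delta Z=-\Omega,\qquad Z(o)=0 .$$
Write $Z=\sum_if_i\eta_i$, with real functions $f_i$ and $SL_2$-invariant elements $\eta_i\in L_2$. Extend $M_f$ to $H$ by letting it act as before on $V^\pm$ and by $f(v)$ on $W_v$. Define an $SL_2$-invariant derivation of $\mathfrak n$ of degree two by
$$N_2h=\sum_i[\eta_i,M_{f_i}h]\qquad(h\in H).$$
We also regard $N_0$ as a derivation, and put $\mathcal N=N_0+N_2$.

The construction below is a graph analogue of Kawazumi's harmonic Magnus expansion [K]. The measure $\Omega$ also occurs in [BD].

**Proposition 4.1.** *There is a homomorphism $\rho:\pi\to\exp\mathfrak n$ with the following properties.*

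(a) *The image $H_{\mathbb Z}$ of $H_1(\Sigma,\mathbb Z)$ in $H$ is a lattice. For the filtration $V^-\subset W\oplus V^-\subset H$, its graded pieces are $(\Lambda^*)^-$, $W_{\mathbb Z}$ and $\Lambda^+$.*

(b) *$\rho$ identifies $\mathfrak n$ and $\mathfrak n/L_3$ with the real Malcev Lie algebras of $\Pi_3$ and $\Pi_2$.*

(c) *The components of $\log\rho(\gamma)$ in $V^+$ and $\wedge^2V^+$ are $c=[q\gamma]$ and $I(q\gamma)-\frac12c\otimes c$.*

(d) *Let $\gamma=\beta\gamma_0\beta^{-1}$, where $\gamma_0$ is a loop in $\Sigma_v$ with class $w\in W_v$. The components of $\log\rho(\gamma)$ in $W$ and $[V^+,W]\cong V\otimes W$ are $w$ and $[q\beta]\otimes w$.*

(e) *$\rho\circ T_*=e^{\mathcal N}\circ\rho$.*

*Proof.* *The annuli.* Put $A=\xi^+$, $R_1=\xi^-$ and $R_2=Z'$. The measure $[A,R_2]\,ds$ has mass zero, because $A$ is harmonic and $R_2$ is exact. So there is a unique exact $L_3$-valued form $R_3$ with $\operatorname{div}R_3=-[A,R_2]\,ds$. The form $R=R_1+R_2+R_3$ satisfies
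$$R'+[A,R]=0,\qquad\omega_v+\sum_{e\text{ leaving }v}R_e(0)=0.\tag{4}$$
For $\tau\in\mathbb R$, give each annulus the connection
$$\Theta_\tau=(A+\tau R)\,ds+R\,d\vartheta,$$
with holonomy $U$ defined by $dU=U\Theta_\tau$. It is flat by the first equation in (4), and $T^*\Theta_0=\Theta_1$.

*The vertex surfaces.* Work in the completed free Lie algebra on $x_i,y_i$ of degree one and $z_j$ of degree two. We claim that there are Lie series $X_i=x_i+\cdots$, $Y_i=y_i+\cdots$ and $K_j$ such that
$$\prod_i(e^{X_i},e^{Y_i})\prod_je^{K_j}e^{z_j}e^{-K_j}=\exp\Big(\sum_i[x_i,y_i]+\sum_jz_j\Big).$$
This is the usual construction of a symplectic expansion (compare [Ma]). The identity holds through degree two with $X_i=x_i$, $Y_i=y_i$ and $K_j=0$. An error of lowest degree $d\ge3$ has the form
$$\sum_i\big([X_i^*,y_i]+[x_i,Y_i^*]\big)+\sum_j[K_j^*,z_j].$$
Subtracting $X_i^*,Y_i^*,K_j^*$ from $X_i,Y_i,K_j$ removes this error without affecting lower degrees. This proves the claim.

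Substitute for the $z_j$ the values $R_e(0)$ on the edges leaving $v$. By (4), the assignments
$$\alpha_i\mapsto e^{X_i},\qquad\beta_i\mapsto e^{Y_i},\qquad p_j\mapsto e^{K_j},\qquad\partial_j\mapsto e^{z_j}$$
respect the relation. They agree with the holonomy of $\Theta_\tau$ on the boundary circles. Van Kampen's theorem gives homomorphisms $\rho_\tau:\pi\to\exp\mathfrak n$ with $\rho_1=\rho_0\circ T_*$. Put $\rho=\rho_0$.

*Properties (a)–(d).* Choose a spanning tree of $\Gamma$. A basis of $H_1(\Sigma,\mathbb Z)$ is given by the core curves of the annuli of the non-tree edges, the loops $\alpha_i,\beta_i$, and lifts of a basis of $\Lambda$. On graded pieces these map to bases of $(\Lambda^*)^-$, $W_{\mathbb Z}$ and $\Lambda^+$. This proves (a).

The induced maps of Malcev Lie algebras are therefore surjective. They are isomorphisms by Labute's theorem [L] that $\operatorname{gr}\pi\otimes\mathbb R\cong L$. This proves (b).

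For (c) and (d), divide $\mathfrak n$ by the ideal spanned by $V^-$, $L_3$ and the part of $L_2$ of weight at most zero. In this quotient the connection is $A\,ds$, the vertex surfaces contribute only elements of the abelian group $\exp W$, and $\gamma_0$ maps to $e^w$. Both formulas follow.

*Property (e).* We first find $\zeta=Z+\zeta_3$, with $\zeta_3:\Gamma\to L_3$ and $\zeta_3(o)=0$, such that
$$\mathcal NA=R+[\zeta,A]-\zeta',\qquad\mathcal NR=[\zeta,R],\qquad\mathcal Nw=[\zeta(v),w]\quad(w\in W_v).\tag{5}$$
The last equation is the definition of $N_2$ on $W_v$. Also by definition, $N_2A$ and $N_2R_1$ are the harmonic parts of $[Z,A]$ and $[Z,R_1]$.

The first equation holds in degrees one and two. In degree three it reads $\zeta_3'=R_3+[Z,A]-N_2A$. The right side is exact, so this defines $\zeta_3$.

The second equation holds in degrees one and two, because $N_0R_1=N_0Z=0$. In degree three it asserts that the exact form $[Z,R_1]-N_2R_1-N_0R_3$ vanishes. The divergence of this form is $([R_2,R_1]+[R_1,R_2])\,ds=0$, so it does. This proves (5).

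On the annuli, (5) gives
$$\mathcal N\Theta_\tau=\partial_\tau\Theta_\tau+[\zeta,\Theta_\tau]-d\zeta .$$
The last two terms are the infinitesimal gauge transformation by $\zeta$. On $\Sigma_v$, the derivation $\mathcal N$ agrees with $\operatorname{ad}\zeta(v)$ on $x_i,y_i,z_j$, and hence on all Lie series in them. Along a based loop the gauge terms cancel, since $\zeta$ is continuous and $\zeta(o)=0$. Therefore
$$\partial_\tau\log\rho_\tau(\gamma)=\mathcal N\log\rho_\tau(\gamma).$$
Integrating from $0$ to $1$ gives (e). ∎

## 5. Proof of Theorem B

Let $k\in\{2,3\}$, and let $\Phi\in\operatorname{Aut}(\Pi_k)$ conjugate $T$ to $T'$ in $\operatorname{Out}(\Pi_k)$. Primes denote objects attached to $T'$. When $k=2$, we work modulo $L_3$ throughout.

By Proposition 4.1, $\Phi$ induces an isomorphism $\mathfrak n\to\mathfrak n'$. Taking logarithms of unipotent automorphisms shows that $\Phi\mathcal N\Phi^{-1}-\mathcal N'$ is an inner derivation.

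Write $\Phi=\exp(u_1+u_2)\circ\phi$, where $\phi$ preserves degrees and $u_i$ is a derivation of degree $i$. Let $\mathfrak o$ be the graded Lie algebra of derivations of $\mathfrak n'$ modulo inner derivations. It is a finite-dimensional $SL_2$-module with lowering operator $\operatorname{ad}N_0'$. Comparing degrees in $\mathfrak o$ gives
$$\phi N_0\phi^{-1}=N_0',\qquad[u_1,N_0']=0,\qquad\phi N_2\phi^{-1}+[u_2,N_0']=N_2'.\tag{6}$$

By the first equation, $\phi$ preserves the filtration $\operatorname{im}N_0\subset\ker N_0\subset H$. Its associated graded map has the form
$$\bar\phi=\phi_V\oplus\phi_W\oplus\phi_V,$$
so it is $SL_2$-equivariant. By Proposition 4.1(a), $\phi_V\Lambda=\Lambda'$ and $\phi_WW_{\mathbb Z}=W'_{\mathbb Z}$.

We have $\phi\omega=\lambda\omega'$ for some real $\lambda$. Taking weight-zero parts gives $\bar\phi\omega=\lambda\omega'$. By Proposition 4.1(a), $\omega^g/g!$ generates $\wedge^{2g}H_{\mathbb Z}$, so $\lambda=\pm1$. If $V\ne0$, positive definiteness of the cycle pairing forces $\lambda=1$, and $\phi_V$ is an isometry. We identify $V$ with $V'$ by $\phi_V$.

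### 5.1. Depth two

Write $\bar v$ for the image of $v$ in $\bar\Gamma$.

**Proposition 5.1.** *There is an isometry $f:\bar\Gamma\to\bar\Gamma'$ inducing $\phi_V$, such that $f(\bar v)=\bar v'$ whenever $\phi_WW_v=W'_{v'}\ne0$.*

*Proof.* In an $SL_2$-module, the kernel of the lowering operator has weights at most zero. So (6) gives $u_1=\operatorname{ad}y+u$, where $y\in H'$ and $u$ does not raise weights. For $h\in L_1$ and $\eta\in L_2$,
$$\Phi(h+\eta)\equiv\phi h+\phi\eta+[y,\phi h]+u(\phi h)\pmod{L_3'}.\tag{7}$$

Let $t^+$ be the weight-one component of $y$. Let $\gamma\in\pi$, let $\gamma'$ represent $\Phi(\gamma)$, and put $c=[q\gamma]=[q'\gamma']$. Take the weight-two component of (7). By Proposition 4.1(c),
$$I(q'\gamma')=I(q\gamma)+t\wedge c.\tag{8}$$
So $\mu_x=\mu_{x'}$ for the Abel–Jacobi maps with $x(o)=t$ and $x'(o')=0$. Theorem 3.2 gives an isometry $f$ with $x'f=x$.

Now suppose $\phi_WW_v=W'_{v'}\neq0$. Take $\gamma$ as in Proposition 4.1(d), with $w$ primitive, and put $w'=\phi_Ww$. By (7), the component of $\log\rho'(\gamma')$ in $V\otimes W'$ is $([q\beta]+t)\otimes w'$. Its image in $J\otimes W'_{\mathbb Z}$ is $x(v)\otimes w'$.

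On the other hand, $[q'\gamma']=0$ and $I(q'\gamma')=0$ by (8). So $q'\gamma'$ lies in the third lower central subgroup of $\pi_1(\Gamma')$. Modulo $\pi^{(3)}$, the loop $\gamma'$ therefore lies in $\ker q'_*$, and so is a product of loops of the kind in Proposition 4.1(d). The components in $W'$ and $V\otimes W'$ are additive on such products. Since $w'\in W'_{v'}$, the image in $J\otimes W'_{\mathbb Z}$ is $x'(v')\otimes w'$.

As $w'$ is primitive, we conclude that $x(v)=x'(v')$. Hence $f(\bar v)=\bar v'$. ∎

This proves the last assertion of Theorem B.

### 5.2. Depth three

Now let $k=3$. For $\alpha,\beta\in H^*$, evaluating $\Omega$ on $(\alpha,\beta)$ gives a real measure $m_{\alpha\beta}$ on $\Gamma$, of mass $\omega(\alpha,\beta)$. Put $\alpha'=\alpha\circ\bar\phi^{-1}$ and $\beta'=\beta\circ\bar\phi^{-1}$.

**Lemma 5.2.** *If $\omega(\alpha,\beta)=0$, then $\mathcal E(m_{\alpha\beta})=\mathcal E(m'_{\alpha'\beta'})$.*

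*Proof.* The weight-zero component of $\phi N_2\phi^{-1}$ is $\bar\phi N_2\bar\phi^{-1}$. By (6), the class of $N_2'-\bar\phi N_2\bar\phi^{-1}$ in $\mathfrak o$ lies in the image of the lowering operator. It is also $SL_2$-invariant, so it is zero. Thus
$$N_2'-\bar\phi N_2\bar\phi^{-1}\ \text{ is inner}.\tag{9}$$

Define $\alpha^\sharp\in H$ by $\psi(\alpha^\sharp)=\omega(\alpha,\psi)$ for all $\psi\in H^*$. For any function $F$ we have $\int F\,d\Omega=(1\otimes M_F)\omega$. Therefore
$$\psi(M_F\alpha^\sharp)=\int F\,dm_{\alpha\psi}.\tag{10}$$

Since $\omega(\alpha,\beta)=0$, the map $h\mapsto\alpha(h)X+\beta(h)Y$ extends to a homomorphism $\chi$ from $L$ to the free Lie algebra on $X,Y$. It kills $\alpha^\sharp$. Moreover $\chi(Z)=F\,[X,Y]$ for a function $F$ with $\Delta F=-m_{\alpha\beta}$. Using (10) and $m_{\alpha\alpha}=0$, we obtain
$$\chi(N_2\alpha^\sharp)=\big[[X,Y],\chi(M_F\alpha^\sharp)\big]=\mathcal E(m_{\alpha\beta})\,[[X,Y],Y].$$
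Adding an inner derivation to $N_2$ does not change the left side, because $\chi(\alpha^\sharp)=0$.

Now $\chi=\chi'\bar\phi$ and $\bar\phi(\alpha^\sharp)=\lambda\alpha'^\sharp$. So (9) gives $\mathcal E(m_{\alpha\beta})=\lambda\,\mathcal E(m'_{\alpha'\beta'})$. Both energies are nonnegative and $\lambda=\pm1$, so they are equal. ∎

*Locating the vertices of positive genus.* For $\alpha,\beta\in W^*$ we have $m_{\alpha\beta}=\sum_v\omega_v(\alpha,\beta)\delta_v$. Each $\omega_v$ is nondegenerate. Hence $\alpha$ lies in a single summand $W_v^*$ if and only if $\mathcal E(m_{\alpha\beta})=0$ for every $\beta\in W^*$ with $\omega(\alpha,\beta)=0$.

By Lemma 5.2, $\phi_W$ therefore matches the nonzero summands $W_v$ with the nonzero summands $W'_{v'}$. This gives a genus-preserving bijection $v\mapsto v'$ between the vertices of positive genus. By Proposition 5.1, $f(\bar v)=\bar v'$.

Let a bar denote the pushforward of a measure to $\bar\Gamma$ or $\bar\Gamma'$. Since $f$ induces $\phi_V$ and $\phi_W\omega_v=\lambda\omega'_{v'}$, we get
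$$f_*\bar m_{\alpha\beta}=\lambda\,\bar m'_{\alpha'\beta'}.\tag{11}$$

*Measuring the bridges.* Call the blocks of $\Gamma$ and its vertices of positive genus *atoms*. Then $H=\bigoplus_PH_P$ over the atoms $P$, where $H_P$ is $H_1(P,\mathbb R)\otimes\mathbb R^2$ for a block and $W_v$ for a vertex. We have a bijection of atoms $P\mapsto P'$ such that $\bar\phi H_P=H'_{P'}$ and $f$ maps the image of $P$ onto the image of $P'$.

For distinct atoms $P,Q$, let $d(P,Q)$ be the total length of the bridges separating them. Choose $\alpha_P,\beta_P\in H_P^*$ with $\omega(\alpha_P,\beta_P)=1$, and likewise for $Q$. Put $\alpha=\alpha_P+\alpha_Q$ and $\beta=\beta_P-\beta_Q$. Then $m_{\alpha\beta}$ is a measure of mass one on $P$ minus a measure of mass one on $Q$.

Its potential has slope $\pm1$ on the bridges separating $P$ from $Q$, and slope zero on the other bridges. On the remaining edges it has the same slopes as the potential of $\bar m_{\alpha\beta}$. Hence
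$$\mathcal E(m_{\alpha\beta})=\mathcal E(\bar m_{\alpha\beta})+d(P,Q).$$
The same formula holds on $\Gamma'$. Lemma 5.2 and (11) give $d(P,Q)=d(P',Q')$.

*Reconstructing the graph.* The fibre $\mathcal T_p$ of $\Gamma\to\bar\Gamma$ over a point $p$ is a tree of bridges, possibly a single point. Each atom whose image contains $p$ meets $\mathcal T_p$ in exactly one point, which we mark by that atom. The distances between these marked points are the numbers $d(P,Q)$. Every leaf of $\mathcal T_p$ is marked, because vertices of genus zero have valence at least three in $\Gamma$.

A finite metric tree is determined by the distances within any finite subset that contains its leaves. So there are isometries $\mathcal T_p\to\mathcal T'_{f(p)}$ respecting the marks. Together with the restrictions of $f$ to the blocks, they form an isometry $\Gamma\to\Gamma'$ that preserves genera. It preserves vertices, since these are exactly the points of positive genus or of valence other than two.

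This proves that condition 2 of Theorem B implies condition 3. By the classification of surfaces, an isomorphism of weighted dual graphs is realized by an orientation-preserving homeomorphism of $\Sigma$ matching the two multicurves. So condition 3 implies condition 1. That condition 1 implies condition 2 is immediate. ∎

## 6. Ceresa classes

### 6.1. Proof of Theorem C(1)

Choose a spanning tree containing $v$ as a vertex. For a vertex $z$, let $\beta_z$ be the tree path from $v$ to $z$, and put $p_z=[\beta_z]$. Orient the edges. For an edge $e$ from $e_0$ to $e_1$, put
$$\gamma_e=\beta_{e_0}\,e\,\beta_{e_1}^{-1},\qquad a_e=[\gamma_e]=p_{e_0}+\ell_eb_e-p_{e_1}.$$
The loop $\gamma_e$ is trivial for tree edges. For the other edges, the $a_e$ and $b_e$ form dual bases of $\Lambda$ and $\Lambda^*$.

Define
$$N:\wedge^2V\otimes V\to V\otimes\wedge^2V,\qquad N\big((a\wedge a')\otimes b\big)=a\otimes(a'\wedge b)-a'\otimes(a\wedge b).$$
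A tensor in $\ker N$ is antisymmetric in its first two indices and symmetric in its last two, so it is zero. Hence $N$ is an isomorphism.

The pointed Ceresa class [ACM, Theorem 6.4], in the form given in [SS1, §1.2], is
$$\operatorname{Cer}_v=\sum_ea_e\otimes\big(b_e\wedge(p_{e_0}+p_{e_1})\big)\in(V\otimes\wedge^2V)\big/N(\wedge^2\Lambda\otimes\Lambda^*).$$
The unpointed class is its image modulo the tensors $\sum_ea_e\otimes(b_e\wedge t)$, $t\in V$.

Put $S(\gamma)=2I(\gamma)-[\gamma]\otimes[\gamma]\in\wedge^2V$. Then $2\mu_v$ is represented by $U=\sum_eS(\gamma_e)\otimes b_e$ modulo $\wedge^2\Lambda\otimes\Lambda^*$. We claim that
$$NU=\operatorname{Cer}_v.\tag{12}$$
This is a tropical form of the Harris–Pulte theorem [P].

Set $m_e=p_{e_0}+p_{e_1}$ and $d_e=p_{e_1}-p_{e_0}$. By (1), $S(\gamma\gamma')=S(\gamma)+S(\gamma')+[\gamma]\wedge[\gamma']$ and $S(e)=0$. Hence
$$S(\gamma_e)=S(\beta_{e_0})-S(\beta_{e_1})+m_e\wedge(a_e+\tfrac12d_e).$$
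Since $\xi$ is harmonic, $\sum_e\big(F(e_1)-F(e_0)\big)\otimes b_e=0$ for every function $F$ on the vertices. So the first two terms contribute nothing to $U$. Using $a_e\wedge b_e=-d_e\wedge b_e$, we find
$$NU=\sum_ea_e\otimes(b_e\wedge m_e)-\tfrac12\sum_e\big(m_e\otimes(d_e\wedge b_e)+d_e\otimes(m_e\wedge b_e)\big).$$
The second sum also vanishes by harmonicity, because
$$\tfrac12(m_e\otimes d_e+d_e\otimes m_e)=p_{e_1}\otimes p_{e_1}-p_{e_0}\otimes p_{e_0}.$$
This proves (12).

The tensor $\sum_ea_e\otimes b_e$ is symmetric, so
$$N\Big(\sum_e(t\wedge a_e)\otimes b_e\Big)=\sum_ea_e\otimes(b_e\wedge t).$$
The pointed class therefore vanishes exactly when $2\mu_v=0$, and the unpointed class exactly when $2\bar\mu=0$. The isometry $-1$ of $\Lambda$ carries $\mu_v$ to $-\mu_v$. Theorem A and Lemma 3.3 complete the proof. ∎

### 6.2. Proof of Theorem C(2)

Let $\mathcal J$ be the Johnson homomorphism from the Torelli group onto $\wedge^3H_{\mathbb Z}/H_{\mathbb Z}$. Its kernel is trivial in $\operatorname{Out}(\Pi_2)$. Let $j$ be a mapping class acting by $-1$ on homology. By definition [CEL, §2], $\nu(T)$ is the class of $\mathcal J(TjT^{-1}j^{-1})$ modulo the image of $T-1$. It vanishes for hyperelliptic graphs by [CEL].

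Conversely, suppose $\nu(T)=0$. Multiplying $j$ on the left by a Torelli element $i$ changes $\mathcal J(TjT^{-1}j^{-1})$ by $(T-1)\mathcal J(i)$. Since $\mathcal J$ is onto, we may choose $j$ to commute with $T$ in $\operatorname{Out}(\Pi_2)$.

Apply Proposition 5.1 with $T'=T$ and $\Phi=j$, so that $\phi=-1$. By Lemma 3.3, we obtain a hyperelliptic involution $f$ of $\bar\Gamma$ that fixes the image of every vertex of positive genus. Since $f$ acts by $-1$ on $\Lambda$, it preserves each block. It therefore fixes every point lying on two blocks.

A nontrivial fibre $\mathcal T_p$ has at least two leaves, which are marked by distinct atoms. So $f$ fixes $p$. Hence $f$ lifts to $\Gamma$, acting as the identity on the bridges. The lift is an involution that fixes the vertices of positive genus and acts by $-1$ on $\Lambda$. Its quotient is thus a tree. ∎

### 6.3. Proof of Corollary D

After a finite extension, which only rescales the graph, we may assume that the point, the rational equivalence and a stable model are defined over $K$. The $l$-adic Ceresa class of $X$ then vanishes for every prime $l$.

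By the comparison in [CEL, §3], this class is the image of $\nu(T)$ under tensoring with $\mathbb Z_l$, where $T$ is the monodromy multitwist. The class $\nu(T)$ lies in a finitely generated abelian group, so it is zero. Apply Theorem C(2). ∎
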